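\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\lam}{\lambda}
\newcommand{\ul}{\underline{\lambda}}
\newcommand{\uw}{\underline{w}}
\newcommand{\uv}{\underline{v}}
\newcommand{\bc}{\mathbb C}
\newcommand{\bq}{\mathbb Q}
\newcommand{\bp}{\mathbb P}
\newcommand{\bl}{\mathbb L}
\newcommand{\co}{\mathcal O}
\newcommand{\cb}{\mathcal B}
\newcommand{\sh}{\mathcal H}
\newcommand{\ct}{\mathcal T}
\newcommand{\Lg}{\mathfrak g}
\newcommand{\Ln}{\mathfrak n}
\newcommand{\ad}{\mathop{\rm ad}\nolimits}
\newcommand{\Ad}{\mathop{\rm Ad}\nolimits}
\newcommand{\Spec}{\mathop{\rm Spec}\nolimits}
\newcommand{\Res}{\mathop{\rm Res}\nolimits}
\newcommand{\chara}{\mathop{\rm Char}\nolimits}
\newtheorem{thm}{Theorem}
\newtheorem{dfn}{Definition}
\newtheorem{exam}{Example}
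\newtheorem{rem}{Remark}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{coro}{Corollary}
\def\pf{\noindent{\it Proof. }}
\def\endpf{\hfill$\bullet$\medskip}

\begin{document}
\title{Closed galleries, theta functions and saturation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that $2$ is a saturation factor for tensor products of representations of $F_4$. This is
optimal, and it was the remaining case of the conjecture of Kapovich and Millson for simple groups
that are not simply laced. We also extend the saturation theorem of Knutson and Tao to all
generalized Demazure modules in type $A$, in particular to all Kostant--Kumar modules. Both results
come from one non-vanishing theorem. The varieties of closed galleries in the spherical building are
log canonical centres on the quotient of a product of flag varieties, and the smallest of them are
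points. At such a point only the stabilizer can prevent the existence of an invariant. For $F_4$ we
overcome the stabilizers of order $3$ and $4$ with a theta function on the affine Grassmannian. If
this function vanished, a differential equation with non-nilpotent leading term would have solutions
that are polynomial in a parameter.
\end{abstract}

\section*{Introduction}

Let $G$ be a complex simple algebraic group with root lattice $Q$. The multiplicity of $V(\mu)$ in
$V(\lam_1)\otimes V(\lam_2)$ counts LS--paths \cite{Lit}, or LS--galleries \cite{GL}, that stay in the
dominant chamber. Such a path has to fold along integral walls. If it may fold along any parallel
hyperplane, then its existence is decided by the linear inequalities of Horn's problem. The
saturation problem asks how much is lost by ignoring integrality. An integer $d$ is a {\it saturation
factor} for $G$ if, for all dominant weights with $\lam_1+\lam_2+\lam_3\in Q$ and all $N\ge1$,
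$$
\big(V(N\lam_1)\otimes V(N\lam_2)\otimes V(N\lam_3)\big)^G\ne0\ \Longrightarrow\
\big(V(d\lam_1)\otimes V(d\lam_2)\otimes V(d\lam_3)\big)^G\ne0 .
$$
Knutson and Tao \cite{KT} proved that $d=1$ will do in type $A$. Let $k_G$ be the least common
multiple of the coefficients of the highest root. Kapovich and Millson \cite{KM2} compared LS--paths
with Hecke paths, the continuous form of the positively folded galleries of \cite{GL}, and showed that
$k_G^2$ is always a saturation factor. They conjectured \cite{KM1,KM2} that one can take $d=1$ if $G$
is simply laced and $d=2$ otherwise. The second half of this conjecture is known in type $C$
\cite{BK}, in type $B$ \cite{BK,HS} and for $G_2$ \cite{KM1}. For $F_4$ the published factor is still
$144$ (see the table in \cite{Res}). We prove (section~\ref{f4}):

\medskip\noindent
{\bf Theorem A.} {\it The saturation factors of $F_4$ are exactly the even positive integers. Hence
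$2$ is a saturation factor for every simple group that is not simply laced.}
\medskip

Galleries describe more than tensor products. Given dominant weights $\ul=(\lam_1,\ldots,\lam_k)$ and
Weyl group elements $\uw=(w_1,\ldots,w_{k-1})$, the corresponding Bott--Samelson variety spans a
submodule $M(\ul,\uw)$ of $V(\lam_1)\otimes\cdots\otimes V(\lam_k)$. This is a generalized Demazure
module in the sense of \cite{LLM}. In terms of Demazure operators,
\begin{equation}\label{char}
\chara M(\ul,\uw)=D_{w_0}\big(e^{\lam_1}D_{w_1}\big(e^{\lam_2}\cdots D_{w_{k-1}}(e^{\lam_k})\cdots\big)\big).
\end{equation}
We show (section~\ref{nonvanishing}):

\medskip\noindent
{\bf Theorem B.} {\it Let $\mu$ be dominant, with $\lam_1+\cdots+\lam_k-\mu\in Q$. Suppose that
$V(N\mu)$ occurs in $M(N\ul,\uw)$ for some $N\ge 1$. If $G$ is of type $A$, then $V(\mu)$ occurs in
$M(\ul,\uw)$. In general $V(k_G\mu)$ occurs in $M(k_G\ul,\uw)$.}
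\medskip

In type $A$, the case $k=2$, $w_1=w_0$ is the theorem of Knutson and Tao. For $k=2$ and arbitrary $w_1$
one gets the Kostant--Kumar modules. Their multiplicities count the dominant LS--paths whose initial
direction is at most $w_1$. Kushwaha, Raghavan and Viswanath \cite{KRV} studied the saturation problem
for them, and solved it for $312$--avoiding and $231$--avoiding permutations and commuting products of
these. Theorem B removes the restriction on the permutation.

Both theorems rest on a geometric statement. Let $C(\ul,\uw)$ be the cone of those products of
highest weight vectors that span $M(\ul,\uw)$ (section~\ref{chains}). Suppose that a point $y$ of the
cone is conjugate under $G$ to $\zeta y$, where $\zeta$ is a primitive $m$--th root of unity. Then a
homogeneous invariant that is non-zero at $y$ has degree divisible by $m$. At a well chosen point this
is the only obstruction:

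\medskip\noindent
{\bf Theorem C.} {\it Assume that $\lam_1+\cdots+\lam_k\in Q$ and that some homogeneous invariant of
positive degree is non-zero on $C(\ul,\uw)$. Then there is a point $y\ne0$ of $C(\ul,\uw)$ with closed
orbit, and a homogeneous invariant, non-zero at $y$, of degree exactly
$$
m=\sharp\{\zeta\in\bc^*\mid \zeta y\in Gy\}.
$$}
To find $y$, we arrange the flags in a cycle and make the relative positions of neighbours as special
as stability allows. The resulting variety of closed galleries is a single orbit, and it is a log
canonical centre. Theorem C then follows from the seminormality of log canonical centres, due to
Ambro and Fujino. The log canonical structure is a relative of the one studied by Kumar and Schwede
on Richardson varieties \cite{KS}.

For $F_4$, Theorem C leaves the cases $m=3$ and $m=4$. Here we regard three flags as three points of
the affine Grassmannian, and use them to modify the trivial bundle on $\bp^1$. If the new bundle is
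trivial for some choice of the flags, the theta function provides the required invariant. Otherwise
the generic bundle carries a Higgs field $\varphi$, and we show that the solution of
$g^{-1}dg=\tau\varphi$ is a polynomial in $\tau$. But for suitable flags fixed by an element of order
$3$ or $4$, the leading term of this equation for large $\tau$ is a non-zero semisimple element, and
this is a contradiction.

Several ingredients of this second argument have well known models. Theta functions play the part of
the determinantal semi-invariants in the proof of saturation by Derksen and Weyman \cite{DW}. Nilpotent
Higgs fields appear as conormal vectors in the work of Laumon \cite{Lau}. The rescaling of a nilpotent
Higgs field by a gauge transformation depending on $\tau$ is a device of WKB analysis, compare
\cite{Sch}. The leading terms are cyclic elements of the kind studied by Kostant \cite{Kos}.

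We do not settle the simply laced half of the conjecture. A proof for $Spin(2n)$ appears in the recent
preprint \cite{OAI}, which is not used here. Remark~\ref{typeE} explains where our argument stops for
$E_7$ and $E_8$.

Section~\ref{chains} fixes the notation. In section~\ref{closed} we study the varieties of closed
galleries, and in section~\ref{nonvanishing} we prove Theorems C and B. The bundles and their theta
function are introduced in section~\ref{bundles}, and the differential equation in
section~\ref{higgs}. Section~\ref{small} treats vector bundles of rank at most four, and the last
section contains the proof of Theorem A.

\section{Chains of Flags}\label{chains}

In the first three sections $G$ is simple and of adjoint type. Fix a maximal torus and a Borel subgroup
$T\subset B$, with root system $\Phi$, Weyl group $W$ and fundamental coweights $\omega_i^\vee$.
Weights and representations are those of the simply connected cover, and $V(\mu^*)$ is the dual of
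$V(\mu)$.

Let $\cb$ be the variety of Borel subgroups, which we also call {\it flags}. We write $d(B',B'')=w$
if the pair $(B',B'')$ lies in the orbit $O_w\subset\cb\times\cb$ of $(B,wBw^{-1})$. For a dominant
weight $\lam$, let $\ell_\lam(B')\subset V(\lam)$ be the line fixed by $B'$. These lines form a line
bundle on $\cb$, whose dual is denoted $L_\lam$.

\begin{dfn}\rm
The cone $C(\ul,\uw)$ is the union of the lines
$\ell_{\lam_1}(B_1)\otimes\cdots\otimes\ell_{\lam_k}(B_k)$, taken over all chains of flags such that
$d(B_j,B_{j+1})\le w_j$ for $1\le j<k$. Its linear span is $M(\ul,\uw)$. If all the $w_j$ are equal to
the longest element $w_0$, we write $C(\ul)$.
\end{dfn}

These cones are closed. By the Borel--Weil theorem, the coordinate ring of $C(\ul)$ is the ring of
sections of $L_{\lam_1}\boxtimes\cdots\boxtimes L_{\lam_k}$. If $\sum\lam_j\in Q$, then $G$ acts on
$C(\ul)$, and the ring of invariants is
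$$
R=\bigoplus_{N\ge0}R_N,\qquad R_N=\big(V(N\lam_1)^*\otimes\cdots\otimes V(N\lam_k)^*\big)^G .
$$

\begin{rem}\label{translation}\rm
Append $\mu^*$ to $\ul$ and $w_0$ to $\uw$. The new cone spans $M(\ul,\uw)\otimes V(\mu^*)$, and the
same holds for all multiples of the weights. So $V(N\mu)$ occurs in $M(N\ul,\uw)$ if and only if some
invariant of degree $N$ is non-zero on $C\big((\ul,\mu^*),(\uw,w_0)\big)$.
\end{rem}

We use the Hilbert--Mumford criterion \cite{MFK} in the form it takes on a product of flag varieties.
Let $\sh$ be the finite set of linear forms
$$
(A_1,\ldots,A_n)\longmapsto\sum_{j=1}^n\la u_jA_j,\omega_i^\vee\ra\qquad(u_1,\ldots,u_n\in W)
$$
on $n$--tuples of rational weights. A point $x\in\cb^n$ determines a subset $\sh(x)\subset\sh$, which
records the positions of its flags relative to the maximal parabolic subgroups of $G$. The point $x$ is
semistable for a dominant tuple $A$ if and only if all forms in $\sh(x)$ are $\le0$ at $A$. For regular
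$A$, it is stable if and only if they are all $<0$. Stable points have finite stabilizers.

\section{Closed Galleries}\label{closed}

Let $n\ge3$ and $X=\cb^n$, and read the indices modulo $n$. For $\uv\in W^n$ set
$$
X_{\uv}=\{(B_1,\ldots,B_n)\in X\mid d(B_j,B_{j+1})=v_j\hbox{ for all }j\}.
$$
Let $D_0\subset\cb\times\cb$ be the complement of the open orbit. It is a reduced divisor of class
$L_\rho\boxtimes L_\rho$. Let $D\subset X$ be the sum of its pull-backs under the $n$ maps
$x\mapsto(B_j,B_{j+1})$. Each flag has two neighbours, so $K_X+D\sim0$. Since $G$ has no characters,
this trivialization is $G$--invariant.

\begin{lem}\label{rational}
Every irreducible component of $X_{\uv}$ is rational.
\end{lem}

\pf
The projection $X_{\uv}\to\cb$ to the first flag is Zariski locally trivial. Choose reduced words for
the $v_j$ and concatenate them. The fibre over $B$ is the variety of galleries
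$(B=B^0,B^1,\ldots,B^l=B)$ of this type in which consecutive chambers are distinct. As in \cite{Deo}
and \cite{GL}, we sort the galleries by their image under the retraction with centre $B$, that is, by
the sequence of positions $d(B,B^a)$. The condition $B^l=B$ depends only on this sequence. Once the
sequence is fixed, each chamber varies, given the previous one, in a point, in $\bc$ or in $\bc^*$. So
the fibre is a finite disjoint union of locally closed subsets of the form $\bc^a\times(\bc^*)^b$.
\endpf

Now fix a regular dominant rational tuple $A$ at which no form in $\sh$ vanishes. Every
$A$--semistable point is then stable. We assume that the stable locus $X^s$ is not empty. It has a
projective geometric quotient $X^s/G$. For log canonical pairs and their centres we refer to
\cite{Kol}. We count the whole variety among the centres.

\begin{prop}\label{centres}
The pair $(X^s,D)$ is log canonical. Each $X_{\uv}\cap X^s$ is smooth, and the closures in $X^s$ of its
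components are log canonical centres. If such a component $Z$ is closed in $X^s$, then $Z$ is a single
$G$--orbit.
\end{prop}

\pf
Consider first two flags. Let $\partial\subset\cb$ be the union of the Schubert divisors, and let
$\pi:\hat\Sigma\to\cb$ be a Bott--Samelson resolution, with its normal crossing boundary
$\hat\partial$. Both $K_{\hat\Sigma}+\hat\partial$ and $\pi^*(K_\cb+\partial)$ have class
$\pi^*L_\rho^{-1}$, see \cite[Section 2.2]{BrK}. Their difference is exceptional and linearly trivial,
so it is zero. Every Schubert variety is the image of a stratum of $(\hat\Sigma,\hat\partial)$. Hence
$(\cb\times\cb,D_0)$ is log canonical, and every $\overline{O_v}$ is a centre. Near a point of $O_v$,
this pair is analytically the product of $O_v$ with a transversal slice $(S_v,\partial S_v)$. The slice
is log canonical, and its origin is a centre.

Let $x=(B_j)\in X_{\uv}\cap X^s$, and let $\Ln_j$ be the nilradical of the Lie algebra of $B_j$, viewed
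as the cotangent space of $\cb$ at $B_j$. The conormal space of $O_{v_j}$ at $(B_j,B_{j+1})$ consists of
the pairs $(a_j,-a_j)$ with $a_j\in\Ln_j\cap\Ln_{j+1}$. Suppose that such covectors add up to zero in
$T_x^*X$. Then all the $a_j$ are equal. Their common value lies in the Lie algebra of the stabilizer of
$x$, so it is zero. The map from a neighbourhood of $x$ to $\prod_jS_{v_j}$ is therefore a submersion.
The divisor $D$ is the pull-back of the boundary, and $X_{\uv}$ is the fibre over the origin. Taking the
product of the resolutions above, we obtain the first two assertions.

The sum of the roots in $\Phi^+\cap v\Phi^+$ is $\rho+v\rho$. So the determinant of the normal bundle of
$O_v$ is equivariantly isomorphic to the restriction of $L_\rho\boxtimes L_\rho$. By the transversality
just proved, the determinant of the normal bundle of $Z$ is the restriction of $-K_X$. Thus $Z$ carries
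a nowhere vanishing invariant form of top degree. Contract it with a generator of
$\bigwedge^{\dim G}\Lg$. On a slice to an orbit this gives a nowhere vanishing top form, invariant under
the finite stabilizer. We get a non-zero top form on the smooth locus of $Z/G$. Since $Z/G$ has quotient
singularities, the form is regular on any resolution \cite{Fre}.

If $Z$ is closed in $X^s$, then $Z/G$ is projective. It is unirational by Lemma~\ref{rational}. A smooth
projective unirational variety of positive dimension has no non-zero regular top form, so $Z/G$ is a
point.
\endpf

\section{The Non-vanishing Theorem}\label{nonvanishing}

We need the following result of Ambro \cite[Section 4]{Amb} and Fujino \cite[Chapter 6]{Fuj}; see also
\cite[Chapter 7]{Kol}.

\begin{thm}\label{seminormal}
Let $(Y,\Delta)$ be a log canonical pair with $K_Y+\Delta\sim_\bq0$, and let $f:Y\to S$ be a projective
morphism with $f_*\co_Y=\co_S$. Then the image of every log canonical centre, with its reduced
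structure, is seminormal.
\end{thm}

\noindent{\it Proof of Theorem C.}
By hypothesis there is a $\ul$--semistable chain $(B_1,\ldots,B_k)$ with $d(B_j,B_{j+1})\le w_j$. We
first close it up to a stable cycle.

Choose two maximal tori of a compact form of $G$ whose complexifications intersect in a finite group.
For each of them take two opposite flags containing it. For the weights $(\rho,\rho,\rho,\rho)$ these
four flags are a zero of the moment map, and their stabilizer is finite. So they form a stable
quadruple. Append them to the chain, to get a point $x_0\in X=\cb^n$ with $n=k+4$. Set
$$
A=(\ul,0,0,0,0)+\epsilon\,(0,\ldots,0,\rho,\rho,\rho,\rho)+\epsilon^2A',
$$
where $A'$ is a general regular dominant tuple and $\epsilon>0$ is small and rational. Since $\sh$ is
finite, no form in $\sh$ vanishes at $A$, the point $x_0$ is $A$--stable, and the first $k$ flags of any
$A$--stable point are $\ul$--semistable. We use the notation of section~\ref{closed}.

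Among the tuples $\uv\le(\uw,w_0,\ldots,w_0)$ such that $X_{\uv}$ meets $X^s$, choose a minimal one.
Then $X_{\uv}\cap X^s$ is closed in $X^s$. By Proposition~\ref{centres} it contains an orbit $Gx$ which
is a log canonical centre of $(X^s,D)$.

Let $\bl\to X^s$ be the total space of the line bundle with fibres
$\ell_{\lam_1}(B_1)\otimes\cdots\otimes\ell_{\lam_k}(B_k)$. Let $D_\bl$ be the sum of the zero section
and the pull-back of $D$. The pair $(\bl,D_\bl)$ is log canonical, $K_\bl+D_\bl$ is equivariantly
trivial, and $\bl|_{Gx}$ is a centre. Let $Y=\bl/G$. By Luna's slice theorem, $Y$ is \'etale locally the
quotient of a smooth slice by a finite group. Define $\Delta$ by the Hurwitz formula, so that
$K_Y+\Delta$ pulls back to the log canonical divisor of each slice. Finite quotients of this kind
preserve log canonical pairs and their centres \cite[Section 2.3]{Kol}. So $(Y,\Delta)$ is log
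canonical, $K_Y+\Delta\sim_\bq0$, and the curve $\Gamma=(\bl|_{Gx})/G$ is a centre.

The natural map $\bl\to C(\ul)$ induces $f:Y\to\Spec R$. Every point of $X^s$ is $\ul$--semistable. So for
sufficiently divisible $N$, the dual of $\bl^{\otimes N}$ descends to a line bundle on the projective
variety $X^s/G$ which is generated by $R_N$. It follows that $f$ is projective. In particular
$H^0(Y,\co_Y)$ is finite over $R$. A homogeneous element of this ring is a rational invariant section
of a line bundle on $X$. It is integral over $R$ and $X$ is normal, so it is regular and lies in $R$.
Hence $f_*\co_Y=\co_{\Spec R}$, and Theorem~\ref{seminormal} shows that $f(\Gamma)$ is seminormal.

Let $\hat x\in C(\ul,\uw)$ be a non-zero vector in the line over $x$. The coordinate ring of $f(\Gamma)$
is the image of $R$ in $\bc[t]$ under $F\mapsto F(t\hat x)$. It is spanned by the powers $t^N$ such that
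$R_N$ does not vanish at $\hat x$. These $N$ form a non-zero semigroup; let $m$ be their greatest common
divisor. All large multiples of $m$ occur. If $b$ were the largest positive multiple that does not, the
ring would contain $t^{2b}$ and $t^{3b}$ but not $t^b$, contrary to seminormality. Therefore $R_m$ does
not vanish at $\hat x$.

Finally, let $Gy$ be the closed orbit in the closure of $G\hat x$. Then $y\in C(\ul,\uw)$, and all
invariants take the same values at $y$ and at $\hat x$. Invariants separate closed orbits. So
$\zeta y\in Gy$ if and only if $F(\zeta y)=F(y)$ for all $F\in R$, that is, if and only if $\zeta^m=1$.
\endpf

We keep $y$ and $m$, and describe the element that causes the obstruction. Let $\zeta$ be a primitive
$m$--th root of unity. Some element of $G$ sends $y$ to $\zeta y$, and so does its semisimple part $s$.
After conjugation we may assume that $s\in T$. Let $H$ be the connected centralizer of $s$ and $\Phi_H$
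its root system. The line $\bc y$ is a point of $\prod_jG/P_{\lam_j}$ fixed by $s$. The components of the
fixed locus of $s$ in $G/P_{\lam_j}$ are $H$--orbits of $T$--fixed points. So there are $u_j\in W$ such
that
\begin{equation}\label{component}
\bc y\in\Xi_H:=\prod_jHu_jP_{\lam_j}/P_{\lam_j}.
\end{equation}
The centre of $H$ acts on $y$ through the character $\chi=\sum_ju_j\lam_j\in Q$. In particular
$\chi(s)=\zeta$.

\begin{lem}\label{order}
Let $\Psi=\Phi\cap\bq\Phi_H$ be the Levi subsystem spanned by $\Phi_H$. Then $m$ divides the least common
multiple of the coefficients of the highest roots of the components of $\Psi$.
\end{lem}

\pf
The orbit of $y$ is closed and $y\ne0$, so the connected centre of $H$ fixes $y$. Hence $\chi$ lies in
$Q\cap\bq\Phi_H$, which is the root lattice of $\Psi$. So $m$ divides the order of the image of $s$ in
the adjoint group with root system $\Psi$. In each simple factor of that group, the image of $s$ has a
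semisimple centralizer. It is therefore conjugate to the exponential of a vertex of the fundamental
alcove, and its order is $1$ or a coefficient of the highest root.
\endpf

\noindent{\it Proof of Theorem B.}
Apply Theorem C to the cone in Remark~\ref{translation}. The coefficients in Lemma~\ref{order} are at
most the largest coefficient $c$ of the highest root of $\Phi$, and $k_G$ is the least common multiple
of $1,\ldots,c$. So $m$ divides $k_G$. A power of the invariant of degree $m$ is an invariant of degree
$k_G$ which is non-zero on the cone. In type $A$ we have $k_G=1$.
\endpf

\begin{coro}
In type $A$, let $\sigma$ be a weight congruent to $\lam_2+\cdots+\lam_k$ modulo $Q$. If $\sigma$ lies in
the Newton polytope of $D_{w_1}(e^{\lam_2}\cdots D_{w_{k-1}}(e^{\lam_k})\cdots)$, then $e^\sigma$ occurs in
this character.
\end{coro}

\pf
By \cite{LLM} this is the character of the span of an irreducible $T$--stable cone, and the character
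for $N\lam_2,\ldots,N\lam_k$ is dual to that of the functions of degree $N$ on the cone. Multiplying
linear functions, we see that $e^{N\sigma}$ occurs there for some $N$. Choose $\lam_1$ so that the
translate of the polytope by $\lam_1$ is dominant. By (\ref{char}), for every $N$ the coefficient of
$e^{N\sigma}$ is the multiplicity of $V(N\lam_1+N\sigma)$ in $M(N\ul,\uw)$. Now apply Theorem B.
\endpf

\section{Bundles on the Projective Line}\label{bundles}

In this section and the next, $G$ is any connected reductive group. Fix three distinct points
$x_1,x_2,x_3\in\bc\subset\bp^1$. Set $\Pi=x_1+x_2+x_3$ and $t_j=z-x_j$, and let $K$ be the canonical
bundle of $\bp^1$. Note that $K(\Pi)\simeq\co(1)$.

Let $\nu_1,\nu_2,\nu_3$ be co-characters of $T$. In the affine Grassmannian, the orbit of $t_j^{-\nu_j}$
under the constant loops is the flag variety $G/P_{\nu_j}$, where $P_{\nu_j}$ has the roots $\al$ with
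$\la\al,\nu_j\ra\ge0$. Set $\Xi=\prod_jG/P_{\nu_j}$.

\begin{dfn}\rm
For $\xi=(g_jP_{\nu_j})\in\Xi$, let $E(\xi)$ be the $G$--bundle on $\bp^1$ which is trivial outside $\Pi$,
and of which $g_jt_j^{-\nu_j}$ is a regular section near $x_j$.
\end{dfn}

Let $V$ be a representation of $G$. The $j$--th flag defines a filtration of $V$, in which $V^{\ge a}$
is the translate by $g_j$ of the sum of the weight spaces of $\nu_j$ with weight $\ge a$. Near $x_j$,
the sections of the associated vector bundle are the Laurent series
\begin{equation}\label{sections}
\sum_av_at_j^a\quad\hbox{with}\quad v_a\in V^{\ge-a}.
\end{equation}
They are preserved by $t_j\,d/dt_j$. So the trivial connection has logarithmic poles on $E(\xi)$; we
denote it by $\nabla$.

By Grothendieck's theorem, $E(\xi)$ is induced from $\co(1)$ by a unique dominant co-character
$\varpi$, its {\it type}. The type is congruent to $\nu_1+\nu_2+\nu_3$ modulo the coroot lattice, and it
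is constant on a dense open subset of $\Xi$. The root $\al$ contributes the summand
$\co(\la\al,\varpi\ra)$ to the adjoint bundle, so
\begin{equation}\label{h0}
h^0(\ad E(\xi)\otimes K)=\sum_{\al\in\Phi}\max(\la\al,\varpi\ra-1,0).
\end{equation}

Suppose now that $G$ is simple and simply connected. Let $\iota$ be the $W$--equivariant linear map from
co-characters to weights with $\iota(\al^\vee)=\al$ for all long roots $\al$.

\begin{prop}\label{theta}
Let the $\nu_j$ be dominant. If $E(\xi)$ is trivial for some $\xi\in\Xi$, then
$V(\iota\nu_1)\otimes V(\iota\nu_2)\otimes V(\iota\nu_3)$ contains a non-zero invariant.
\end{prop}

\pf
We use the standard facts about the theta divisor, see \cite{Fal,KNR}. The Picard group of the stack of
$G$--bundles on $\bp^1$ has a generator whose pull-back to the affine Grassmannian, at any point of
$\bp^1$, is the line bundle of level one. This generator has a section $\Theta$ which vanishes exactly
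at the non-trivial bundles. In the basic representation, the point $t^{-\nu}$ corresponds to an extremal
vector, and this vector is a highest weight vector for $G$ of weight $\iota\nu$. So the line bundle of
level one restricts to $L_{\iota\nu}$ on $G/P_\nu$.

The pull-back of $\Theta$ to $\Xi$ is therefore a section of
$L_{\iota\nu_1}\boxtimes L_{\iota\nu_2}\boxtimes L_{\iota\nu_3}$, and it is non-zero by hypothesis. Its
divisor is $G$--stable and $G$ has no characters, so the section is invariant.
\endpf

\section{Higgs Fields on the Generic Bundle}\label{higgs}

A {\it Higgs field} on $E(\xi)$ is an element $\varphi$ of $H^0(\ad E(\xi)\otimes K)$. We view it as a
rational $1$--form with values in $\Lg$, regular outside $\Pi$. Fix a point $z_0\in\bc$ outside $\Pi$.

\begin{dfn}\rm
Let $g_\tau(z)\in G$ be the solution of
$$
g_\tau^{-1}dg_\tau=\tau\varphi,\qquad g_\tau(z_0)=1 .
$$
The Higgs field $\varphi$ is called {\it polynomial} if the Taylor series of $\Ad g_\tau$ in $\tau$ has
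only finitely many non-zero terms.
\end{dfn}

\begin{prop}\label{polynomial}
Suppose that the type of $E(\xi')$ is constant for $\xi'$ in a Zariski open neighbourhood $\Xi^\circ$ of
$\xi$. Then every Higgs field on $E(\xi)$ is polynomial.
\end{prop}

\pf
Let $\ct$ be the variety of pairs $(\xi',g)$, where $\xi'\in\Xi^\circ$ and $g:E(\xi)\to E(\xi')$ is an
isomorphism. An isomorphism class of bundles is a smooth locally closed substack of the stack of all
bundles, and $\Xi^\circ$ is reduced. So $\ct\to\Xi^\circ$ is a torsor under the automorphism group of
$E(\xi)$, and $\ct$ is smooth.

We view $g$ as a regular map $\bp^1-\Pi\to G$; it determines $\xi'$. The tangent vectors of $\ct$ at $g$
are the products $b\,g$, where $b$ is a regular map $\bp^1-\Pi\to\Lg$ with the following property:
\begin{equation}\label{tangent}
\hbox{for each $j$ there is a $c_j\in\Lg$ such that $b-c_j$ is a section of $\ad E(\xi')$ near $x_j$.}
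\end{equation}
Such a vector moves the $j$--th flag by $c_j$. Since $\ct\to\Xi^\circ$ is a submersion, every triple
$(c_1,c_2,c_3)\in\Lg^3$ occurs.

Let $\varphi'$ be a Higgs field on $E(\xi')$. Pair it with $b$ by an invariant non-degenerate form on
$\Lg$. The $1$--form $(b-c_j,\varphi')$ is regular at $x_j$, so the residue theorem gives
$$
\sum_j\big(c_j,\Res_{x_j}\varphi'\big)=0 .
$$
The $c_j$ are arbitrary, hence $\varphi'$ has no residues. So $\varphi'=d\psi$ for a unique rational
function $\psi$ with $\psi(z_0)=0$. Integrating the series (\ref{sections}) term by term, we see that
$\psi$ satisfies (\ref{tangent}), with $c_j$ its constant term at $x_j$.

Now let $\varphi$ be a Higgs field on $E(\xi)$. For $g\in\ct$, apply this to $\varphi'=\Ad(g)\varphi$, and
call the primitive $\psi_g$. Then $g\mapsto\psi_g\,g$ is a vector field on $\ct$. Let $g_\tau$ be its
integral curve through $g_0=1$, defined for small $\tau$. We have $g_\tau(z_0)=1$ and
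$$
\frac{\partial}{\partial\tau}\big(g_\tau^{-1}dg_\tau\big)=\Ad(g_\tau^{-1})\,d\psi_{g_\tau}=\varphi .
$$
So $g_\tau$ is the solution in the definition above. By (\ref{sections}), the poles of $\Ad g$ are bounded
uniformly for $g\in\ct$. All Taylor coefficients of $\Ad g_\tau$ in $\tau$ therefore lie in one finite
dimensional space of rational functions. The coefficient of $\tau^a$ is an $a$--fold iterated integral
starting at $z_0$, so it vanishes at $z_0$ to order at least $a$. Hence it is zero for large $a$.
\endpf

The next lemma is the tool for showing that a Higgs field is not polynomial. We write $e_\gamma$ for a
root vector. A rational co-character $\eta$ of $T$ defines a grading $\Lg=\bigoplus_a\Lg_a$.

\begin{lem}\label{wkb}
Let $\varphi$ be a non-zero Higgs field. Let $\Sigma$ be a set of roots of degree $1$ for $\eta$, and let
$\be$ be a root. Assume that:
\begin{itemize}
\item[({\it i\/})] $\be$ is a linear combination of the roots in $\Sigma$ with strictly positive
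coefficients;
\item[({\it ii\/})] no difference of two elements of $\{\be\}\cup(-\Sigma)$ is a root;
\item[({\it iii\/})] on some disc outside $\Pi$ there is a holomorphic map $h$ to $G$ such that
$$
h^{-1}h'\in\sum_{\gamma\in\Sigma}\bc^*e_{-\gamma}+\Lg_{\ge0}
\qquad\hbox{and}\qquad \Ad(h^{-1})\varphi\in\bc\,e_\be\,dz .
$$
\end{itemize}
Then $\varphi$ is not polynomial.
\end{lem}

\pf
Let $\theta(z)$ be the component of degree $-1$ of $h^{-1}h'$, and write
$\Ad(h^{-1})\varphi=e(z)\,dz$. Choose a point $z_1$ of the disc with $e(z_1)\ne0$, and set
$\Lambda=\theta(z_1)+e(z_1)$.

We first show that $\ad\Lambda$ is not nilpotent. By ({\it i\/}) the $T$--orbit of $\Lambda$ is closed. Let
$\Lambda_0$ be a point of minimal norm in it, for a norm invariant under a compact form of $G$ adapted
to $T$. The Cartan component of $[\Lambda_0,\Lambda_0^*]$ vanishes by minimality, and the other
components vanish by ({\it ii\/}). So $\ad\Lambda_0$ is a non-zero normal operator, and it is not
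nilpotent.

Suppose that $\varphi$ is polynomial. Let $p>0$ be the degree of $\be$. For real $r\ge1$ put
$\tau=r^{p+1}$ and $F=\Ad(g_\tau h)\,r^{\ad\eta}$. Then
$$
F^{-1}F'=r\,\ad\big(\theta(z)+e(z)\big)+O(1)\qquad(r\to\infty),
$$
uniformly near $z_1$. Hence $F(z_1)^{-1}F(z_1+u/r)$ tends to $\exp(u\ad\Lambda)$, uniformly for $u$ in
compact subsets of $\bc$.

On the other hand, $\Ad g_\tau$ has determinant $1$, so its inverse is also polynomial in $\tau$. Thus
$F(z_1)^{-1}F(z)$ is a finite sum $\sum_{a\le a_0}r^aF_a(z)$, where the $F_a$ are holomorphic and do not
depend on $r$. After the substitution $z=z_1+u/r$, the coefficient of $u^l$ is $O(r^{a_0-l})$. It follows
that $(\ad\Lambda)^l=0$ for $l>a_0$, a contradiction.
\endpf

\section{Vector Bundles of Small Rank}\label{small}

Here $G=GL_r$, and we regard $E=E(\xi)$ as a vector bundle. Its $\nabla$--stable subbundles are those
generated by the subspaces $U\subset\bc^r$. By (\ref{sections}), the degree of such a subbundle is the
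sum of the weights of the three filtrations induced on $U$. So the Hilbert--Mumford criterion reads as
follows (compare \cite{Kly}): $\xi$ is {\it semistable} for $SL_r$ and the weights $\nu_j$ if and only if
no $\nabla$--stable subbundle has a larger slope than $E$.

Adding a central co-character to $\nu_1$ changes the degree of $E$ by a multiple of $r$. We normalize the
degree $d$ by $0\le d<r$.

\begin{prop}\label{frames}
Let $(r,d)$ be one of $(2,1)$, $(3,1)$, $(3,2)$, $(4,2)$, and suppose that $\Xi$ contains a semistable
point. Then for general $\xi$ we have $E\simeq\co(1)^d\oplus\co^{r-d}$. Moreover, there are a rational
co-character $\eta$, a set $\Sigma$ of positive roots of degree $1$, and a holomorphic map $h$ to $SL_r$,
defined near a general point of $\bp^1$, such that:
\begin{itemize}
\item the first $d$ columns of $h(z)$ span the fibre of the subbundle $S=\co(1)^d$;
\item $h^{-1}h'\in\sum_{\gamma\in\Sigma}\bc^*e_{-\gamma}+\Lg_{\ge0}$;
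\item no two roots in $\Sigma$ differ by a root, and the fundamental weight $\omega_d$ of $SL_r$ is a
combination of the roots in $\Sigma$ with strictly positive coefficients.
\end{itemize}
\end{prop}

\pf
Take $\xi$ semistable and in the open set where the type is constant. Write $E=\bigoplus\co(a_i)$ with
$a_1\ge\cdots\ge a_r$, and let $E_i$ be the sum of the first $i$ summands. The connection induces
$\co$--linear maps $E_i\to(E/E_i)\otimes\co(1)$. If $a_i>a_{i+1}$, then $E_i$ has a larger slope than
$E$, so this map is not zero. Hence $a_i-a_{i+1}\le1$ for all $i$. For the pairs $(r,d)$ in our list, this
leaves the type in the statement and, for $r=4$, the type $(2,1,0,-1)$.

Suppose the type is $(2,1,0,-1)$. For reasons of degree, $\nabla$ maps $E_i$ into $E_{i+1}\otimes K(\Pi)$,
and none of $E_1,E_2,E_3$ is $\nabla$--stable. So if $v(z)\in\bc^4$ is a local generator of $E_1$ near a
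general point, then $h=(v,v',v'',v''')$ is a frame adapted to the filtration. The line bundle
$\mathcal Hom(E/E_3,E_1)$ has degree $3$, so it carries a non-zero Higgs field. In the frame $h$ this
field is a multiple of the highest root vector. Apply Lemma~\ref{wkb} with $\eta=\rho^\vee$, with $\Sigma$
the set of simple roots and with $\be$ the highest root. The field is not polynomial, contrary to
Proposition~\ref{polynomial}. So this type does not occur.

Now $E=\co(1)^d\oplus\co^{r-d}$. The map $S\to(E/S)\otimes\co(1)$ induced by $\nabla$ is a non-zero
constant matrix. Its rank is $1$ or $2$.

Suppose the rank is $2$, so that $r=4$. Take a local basis $(v_1,v_2)$ of $S$ and put
$h=(v_1,v_2,v_1',v_2')$. We can use $\eta=\omega_2^\vee$ and
$\Sigma=\{\epsilon_1-\epsilon_3,\ \epsilon_2-\epsilon_4\}$; the sum of these two roots is $2\omega_2$.

Suppose the rank is $1$. If $d=1$, let $v$ be a local generator of $S$. If $d=2$, let $v$ generate the
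kernel of the matrix. This kernel is a line bundle of degree $1$, so it is not $\nabla$--stable, and
$v,v'$ span $S$ at a general point. In both cases $v,\ldots,v^{(d)}$ span, at a general point, a subbundle
of rank $d+1$ and degree $d$. If $d+1<r$, then $r=d+2$, and this subbundle has a larger slope than $E$,
so it is not $\nabla$--stable. Hence $h=(v,v',\ldots,v^{(r-1)})$ is a frame at a general point. We can use
$\eta=\rho^\vee$ and the set $\Sigma$ of all simple roots.

Finally, we divide $h$ by an $r$--th root of its determinant. This changes $h^{-1}h'$ only by a scalar
matrix.
\endpf

\section{The Group $F_4$}\label{f4}

Let $G$ be of type $F_4$. It is both adjoint and simply connected, and every weight lies in $Q$. Let
$\al_1,\al_2$ be the long and $\al_3,\al_4$ the short simple roots, so that the extended Dynkin diagram
is the chain
$$
\al_0\ \hbox{---}\ \al_1\ \hbox{---}\ \al_2\Longrightarrow\al_3\ \hbox{---}\ \al_4 .
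$$
The highest root $-\al_0$ and its coroot are
\begin{equation}\label{marks}
-\al_0=2\al_1+3\al_2+4\al_3+2\al_4,\qquad -\al_0^\vee=2\al_1^\vee+3\al_2^\vee+2\al_3^\vee+\al_4^\vee .
\end{equation}
For a short root $\al$ we have $\iota(\al^\vee)=2\al$. So the image of $\iota$ contains $2Q$.

\begin{lem}\label{open}
A non-trivial $G$--bundle on $\bp^1$ has a non-zero Higgs field. The space of Higgs fields has dimension
one if and only if the type is the coroot of the highest root.
\end{lem}

\pf
Let $\varpi\ne0$ be dominant. By (\ref{marks}), the highest root takes a value $\ge2$ on $\varpi$, with
equality only for $\omega_1^\vee=-\al_0^\vee$ and $\omega_4^\vee$. The number of roots taking the value
$2$ is one for $\omega_1^\vee$ and seven for $\omega_4^\vee$. Now use (\ref{h0}).
\endpf

\begin{thm}\label{main}
Let $\lam_1,\lam_2,\lam_3$ be dominant weights of $F_4$. If
$V(N\lam_1)\otimes V(N\lam_2)\otimes V(N\lam_3)$ contains a non-zero invariant for some $N\ge1$, then so
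does $V(2\lam_1)\otimes V(2\lam_2)\otimes V(2\lam_3)$.
\end{thm}

\pf
Suppose it does not. Let $\nu_j$ be the dominant co-character with $\iota\nu_j=2\lam_j$. Then
$P_{\nu_j}=P_{\lam_j}$. By Proposition~\ref{theta}, none of the bundles $E(\xi)$, $\xi\in\Xi$, is trivial.

\smallskip
{\it The subgroup $H$.} Apply Theorem C to $C(\ul)$, and let $y$, $m$, $s$, $H$ and the $u_j$ be as in
section~\ref{nonvanishing}. There is an invariant of degree $m$ and none of degree $2$, so $m>2$. The
proper Levi subsystems of $F_4$ are of classical type, so Lemma~\ref{order} shows that $H$ is semisimple.
Thus $s$ is conjugate to the exponential of a vertex of the fundamental alcove, and its order is
divisible by $m$. After conjugation, we are in one of two cases:
$$
\begin{array}{cll}
\hbox{order of }s&\hbox{simple roots of }H&\hbox{simply connected cover of }H\\[3pt]
3&\al_0,\al_1;\ \al_3,\al_4&SL_3\times SL_3\\
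4&\al_0,\al_1,\al_2;\ \al_4&SL_4\times SL_2 .
\end{array}
$$
Let $Q^\vee\supset Q_H^\vee$ be the coroot lattices of $G$ and $H$. We claim that every non-zero class in
$Q^\vee/Q_H^\vee$ has two properties. It contains the coroot of a long root, and on each of the two
factors of $H$ it gives a pair $(r,d)$ from the list in Proposition~\ref{frames}.

In the first case, (\ref{marks}) shows that the quotient has order $3$, and its non-zero classes are those
of $\pm\al_2^\vee$. The coroot $\al_2^\vee$ takes the value $-1$ on $\al_1$ and $\al_3$, and the value $0$
on $\al_0$ and $\al_4$. So both degrees are prime to $3$. In the second case the quotient has order $2$.
Its non-zero class contains $\al_3^\vee$, and also $\al_2^\vee+\al_3^\vee$, the coroot of the long root
$\al_2+2\al_3$. The coroot $\al_3^\vee$ takes the values $0,0,-2$ on $\al_0,\al_1,\al_2$, and the value
$-1$ on $\al_4$. So the pairs are $(4,2)$ and $(2,1)$. This proves the claim.

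\smallskip
{\it The bundles on $\Xi_H$.} For $\xi$ in the subvariety $\Xi_H\subset\Xi$ defined in (\ref{component}),
the bundle $E(\xi)$ is induced from the $H$--bundle $E_H(\xi)$ attached to the co-characters $u_j\nu_j$.
The type of $E_H(\xi)$ is congruent to $\nu=\sum u_j\nu_j$ modulo $Q_H^\vee$. The weight $\iota\nu=2\chi$
takes the value $\zeta^2\ne1$ on $s$, whereas all weights in $\iota(Q_H^\vee)$ are trivial on $s$. So the
class of $\nu$ is not zero.

By the claim, this class contains $\be^\vee$ for a long root $\be$. After conjugating by the Weyl group
of $H$, we may assume that $\be$ is dominant for $H$. Since $\be$ is long and does not lie in $\Phi_H$,
the coroot $\be^\vee$ takes only the values $0,\pm1$ on $\Phi_H$. It is therefore the minuscule
co-character of $H$ in the class of $\nu$. On a factor with pair $(r,d)$ it is $\omega_d^\vee$.

The point $\bc y\in\Xi_H$ is semistable for $G$, hence for each factor of $H$. On each factor, the weights
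$u_j\lam_j$ correspond to the co-characters $u_j\nu_j$ under a positive multiple of the standard form. So
Proposition~\ref{frames} applies to both factors, after lifting their co-characters from $PGL_r$ to
$GL_r$. For general $\xi\in\Xi_H$ it shows that $E_H(\xi)$ has type $\be^\vee$. Fix such a $\xi$.

By Lemma~\ref{open}, the Higgs fields on $E(\xi)$ form a line $\bc\varphi$. The condition
$h^0(\ad E(\xi')\otimes K)\le1$ defines an open neighbourhood of $\xi$ in $\Xi$. No $E(\xi')$ is trivial, so
Lemma~\ref{open} shows that the type is constant on this neighbourhood. By Proposition~\ref{polynomial},
$\varphi$ is polynomial.

\smallskip
{\it The contradiction.} Take the frames, co-characters and sets of roots given by
Proposition~\ref{frames} for the two factors. Together they define a holomorphic map $h$ from a disc to
$H$, a rational co-character $\eta$ of $T$, and a set $\Sigma$ of positive roots of $H$. We check the
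hypotheses of Lemma~\ref{wkb}.

On each factor, $\be$ restricts to a positive multiple of $\omega_d$. Since $H$ is semisimple of maximal
rank, ({\it i\/}) follows.

For $\gamma\in\Sigma$ we have $\la\gamma,\be^\vee\ra\ge0$. So $\be+\gamma$ is longer than the long root
$\be$, and it is not a root. If the difference of two elements of $\Sigma$ were a root, it would be
trivial on $s$ and hence a root of $H$. This is excluded by Proposition~\ref{frames} if the two roots lie
in the same factor, and it is impossible if they lie in different factors. This proves ({\it ii\/}).

The subbundles $S$ of the two factors define the Harder--Narasimhan reduction of $E_H(\xi)$ to the
parabolic subgroup of $H$ attached to $\be^\vee$, and $h$ is a local section of this reduction. The
parabolic subgroup preserves the line $\bc e_\be$. The associated subbundle of $\ad E(\xi)$ is $\co(2)$,
so $\varphi$ takes its values in it. Hence $\Ad(h^{-1})\varphi\in\bc\,e_\be\,dz$, and ({\it iii\/}) holds.

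By Lemma~\ref{wkb}, $\varphi$ is not polynomial. This contradiction proves the theorem.
\endpf

Powers of an invariant of degree $2$ show that every even positive integer is a saturation factor for
$F_4$. The following example shows that no odd integer is one. With the results of \cite{BK,HS,KM1}
recalled in the introduction, this completes the proof of Theorem A.

\begin{exam}\rm
Let $\lam_1=\lam_2=\omega_2$ and $\lam_3=\omega_1+\omega_2+\omega_4=2\omega_2-\al_2-\al_3$. All
representations of $F_4$ are self-dual, so the invariants of degree $N$ are counted by the multiplicity of
$V(N\lam_3)$ in $V(N\omega_2)\otimes V(N\omega_2)$. Since $2\omega_2-\lam_3$ involves only $\al_2$ and
$\al_3$, this multiplicity can be computed in the Levi subgroup of type $B_2$. There all three
representations become the space of harmonic polynomials of degree $N$ on $\bc^5$. The $SO_5$--invariants
of three isotropic vectors are generated by their three scalar products. So the multiplicity is $1$ for
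even $N$ and $0$ for odd $N$.
\end{exam}

\begin{rem}\label{typeE}\rm
Sections~\ref{chains}--\ref{higgs} do not depend on the type of $G$. What is special to $F_4$ is that the
factors of $H$ are covered by Proposition~\ref{frames}. For $E_7$ and $E_8$ one also meets pairs such as
$(r,d)=(6,2)$, $(5,2)$ and $(9,3)$. For these, the degree estimates of section~\ref{small} no longer
produce a frame as in Lemma~\ref{wkb}, and our argument does not prove the conjectured factor $1$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{Amb} F. Ambro, {\it Quasi-log varieties}, Proc. Steklov Inst. Math. {\bf 240} (2003), 214--233.

\bibitem{BK} P. Belkale and S. Kumar, {\it Eigencone, saturation and Horn problems for symplectic and odd
orthogonal groups}, J. Algebraic Geom. {\bf 19} (2010), 199--242.

\bibitem{BrK} M. Brion and S. Kumar, {\it Frobenius splitting methods in geometry and representation
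theory}, Progr. Math. {\bf 231}, Birkh\"auser, 2005.

\bibitem{Deo} V. Deodhar, {\it On some geometric aspects of Bruhat orderings. I}, Invent. Math. {\bf 79}
(1985), 499--511.

\bibitem{DW} H. Derksen and J. Weyman, {\it Semi-invariants of quivers and saturation for
Littlewood--Richardson coefficients}, J. Amer. Math. Soc. {\bf 13} (2000), 467--479.

\bibitem{Fal} G. Faltings, {\it Algebraic loop groups and moduli spaces of bundles}, J. Eur. Math. Soc.
{\bf 5} (2003), 41--68.

\bibitem{Fre} E. Freitag, {\it \"Uber die Struktur der Funktionenk\"orper zu hyperabelschen Gruppen. I},
J. Reine Angew. Math. {\bf 247} (1971), 97--117.

\bibitem{Fuj} O. Fujino, {\it Foundations of the minimal model program}, MSJ Memoirs {\bf 35}, Math. Soc.
Japan, 2017.

\bibitem{GL} S. Gaussent and P. Littelmann, {\it LS galleries, the path model, and MV cycles}, Duke Math.
J. {\bf 127} (2005), 35--88.

\bibitem{HS} J. Hong and L. Shen, {\it Tensor invariants, saturation problems, and Dynkin automorphisms},
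Adv. Math. {\bf 285} (2015), 629--657.

\bibitem{KM1} M. Kapovich and J. Millson, {\it Structure of the tensor product semigroup}, Asian J. Math.
{\bf 10} (2006), 493--540.

\bibitem{KM2} M. Kapovich and J. Millson, {\it A path model for geodesics in Euclidean buildings and its
applications to representation theory}, Groups Geom. Dyn. {\bf 2} (2008), 405--480.

\bibitem{Kly} A. Klyachko, {\it Stable bundles, representation theory and Hermitian operators}, Selecta
Math. {\bf 4} (1998), 419--445.

\bibitem{KT} A. Knutson and T. Tao, {\it The honeycomb model of $GL_n(\bc)$ tensor products I}, J. Amer.
Math. Soc. {\bf 12} (1999), 1055--1090.

\bibitem{Kol} J. Koll\'ar, {\it Singularities of the minimal model program}, Cambridge Tracts in Math.
{\bf 200}, Cambridge Univ. Press, 2013.

\bibitem{Kos} B. Kostant, {\it The principal three-dimensional subgroup and the Betti numbers of a complex
simple Lie group}, Amer. J. Math. {\bf 81} (1959), 973--1032.

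\bibitem{KNR} S. Kumar, M. S. Narasimhan and A. Ramanathan, {\it Infinite Grassmannians and moduli spaces
of $G$-bundles}, Math. Ann. {\bf 300} (1994), 41--75.

\bibitem{KS} S. Kumar and K. Schwede, {\it Richardson varieties have Kawamata log terminal singularities},
Int. Math. Res. Not. (2014), 842--864.

\bibitem{KRV} M. S. Kushwaha, K. N. Raghavan and S. Viswanath, {\it The saturation property for refined
Littlewood--Richardson coefficients}, preprint, 2022.

\bibitem{LLM} V. Lakshmibai, P. Littelmann and P. Magyar, {\it Standard monomial theory for Bott--Samelson
varieties}, Compositio Math. {\bf 130} (2002), 293--318.

\bibitem{Lau} G. Laumon, {\it Un analogue global du c\^one nilpotent}, Duke Math. J. {\bf 57} (1988),
647--671.

\bibitem{Lit} P. Littelmann, {\it A Littlewood--Richardson rule for symmetrizable Kac--Moody algebras},
Invent. Math. {\bf 116} (1994), 329--346.

\bibitem{MFK} D. Mumford, J. Fogarty and F. Kirwan, {\it Geometric invariant theory}, third edition,
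Springer, 1994.

\bibitem{OAI} OpenAI, {\it Tensor saturation for even spin groups}, preprint, September 2026,
github.com/openai/math.

\bibitem{Res} N. Ressayre, {\it On the tensor semigroup of affine Kac--Moody Lie algebras}, J. Amer. Math.
Soc. {\bf 35} (2022), 309--360.

\bibitem{Sch} S. Schulz, {\it Nilpotent Higgs bundles and families of flat connections}, preprint, 2022.

\end{thebibliography}
\end{document}
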